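\documentclass[leqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,esint,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem*{claim}{Claim}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\sA}{\mathscr{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\osc}{\operatorname*{osc}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Gradient Regularity for the Subelliptic $p$-Laplace Equation]{Nilpotent Approximation and Sharp Gradient Regularity for the Subelliptic $p$-Laplace Equation}
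\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper we solve the $C^{1,\alpha}$ regularity problem for equations of $p$-Laplace type built on H\"ormander vector fields. For every $p\in(1,\infty)$ and every bracket-generating system, of any step and equiregular or not, we show that weak solutions have a locally H\"older continuous horizontal gradient. For the $p$-Laplacian of a system of $m$ vector fields we reach every exponent below the optimal exponent of $\R^m$, and this is sharp on each Carnot group of rank $m$. When $m=2$ the exponent is explicit, and the $C^{p'}$ regularity conjecture holds. The proof is a blow-up in privileged coordinates. It reduces the problem to a Liouville theorem on the nilpotent approximation, which we establish by comparing a solution with its translates by commutators.
\end{abstract}

\maketitle

\section{Introduction}
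This paper deals with the interior regularity of solutions of the subelliptic $p$-Laplace equation,
\begin{equation}\label{eq:intro}
 \sum_{1\leq j\leq m}X_j^*\left(|Xu|^{p-2}X_ju\right)=f, \qquad 1<p<\infty,
\end{equation}
and of more general equations with the same growth. Here $X_1,\ldots,X_m$ are smooth vector fields satisfying H\"ormander's bracket condition, $Xu=(X_1u,\ldots,X_mu)$ is the horizontal gradient, and $f$ is bounded. When $f=0$ the solutions are called $p$-harmonic. Precise definitions are given in Section~\ref{sec:def}.

In Euclidean space the gradient of a solution is H\"older continuous. This goes back to Ural'tseva~\cite{Ur}, and the full range of $p$ is covered in~\cite{DB,Le,To}. For H\"ormander vector fields, Capogna-Danielli-Garofalo~\cite{CDG} proved in 1993 that the solutions themselves are H\"older continuous. It has been a basic problem since then to decide whether $Xu$ is locally bounded and H\"older continuous. The difficulty is that differentiating~\eqref{eq:intro} produces derivatives of $u$ along commutators, which the energy does not control.

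Equations with quadratic growth on Carnot groups were treated by Capogna~\cite{Ca1,Ca2}. For $p\neq2$, the case of the Heisenberg groups was settled by Zhong~\cite{Zh} and Mukherjee-Zhong~\cite{MZ}, after results for restricted ranges of $p$ (see, e.g., \cite{MM,MZZ}). This was extended to contact manifolds by Capogna-Citti-Le Donne-Ottazzi~\cite{CCLO} and to step~2 structures on compact semisimple groups by Domokos-Manfredi~\cite{DM}. The closest result to ours is that of Citti-Mukherjee~\cite{CM}, who obtained $C^{1,\alpha}$ regularity for H\"ormander systems of step~2. These works differentiate the equation and rely on Caccioppoli inequalities that mix horizontal and vertical derivatives. To our knowledge, in higher step even the boundedness of $Xu$ has remained open for general Carnot groups, and the best exponent was not known on the first Heisenberg group.

We solve the problem for all H\"ormander systems and all $p\in(1,\infty)$. Namely, for every compact subset $K$ of the domain, we prove an estimate
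\begin{equation}\label{eq:intro-estimate}
 \sup_K|Xu|+\sup_{x,x'\in K,\ x\neq x'}\frac{|Xu(x)-Xu(x')|}{d(x,x')^\alpha}\leq C\left(\|u\|_\infty+\|f\|_\infty^{\frac1{p-1}}\right),
\end{equation}
where $d$ is the Carnot-Carath\'eodory distance. The result covers general operators of $p$-Laplace type with H\"older coefficients, and $\alpha$ depends on the vector fields only through their number (Theorem~\ref{thm:main}).

We also identify the exponent. For $p$-harmonic functions, \eqref{eq:intro-estimate} holds for every $\alpha<\alpha(m,p)$, where $\alpha(m,p)\in(0,1]$ is the optimal exponent of $\R^m$. This threshold is sharp on every Carnot group of rank $m$ (Theorem~\ref{thm:sharp}). Thus the brackets cause no loss in the H\"older exponent of the gradient, except possibly at the endpoint, which we do not treat. For two vector fields, e.g., on the first Heisenberg group, on the Engel and Cartan groups, or in the Grushin plane, we get
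\begin{equation*}
 \alpha(2,p)=\min\biggl\{1,\frac{p+\sqrt{p^2+12p-12}}{6(p-1)}\biggr\},
\end{equation*}
which is the planar exponent of Iwaniec-Manfredi~\cite{IM}. If in addition $p>2$ and $f$ is merely bounded, then~\eqref{eq:intro-estimate} holds with the optimal exponent $\alpha=1/(p-1)$ (Corollary~\ref{cor:rank2}). In the Euclidean plane this is the $C^{p'}$ regularity theorem of Ara\'ujo-Teixeira-Urbano~\cite{ATU}.

We never differentiate the equation. Our starting point is the nilpotent approximation, which originates in the work of Rothschild-Stein~\cite{RS} and is studied systematically by Choi-Ponge~\cite{CP}. In privileged coordinates, the anisotropic rescalings of the vector fields converge in the $C^\infty$-topology to left-invariant vector fields on a graded nilpotent group $G$. If~\eqref{eq:intro-estimate} fails, then rescaling at the worst point and scale yields an entire solution $v$ on $G$ which is not affine, but whose distance to affine functions grows less than quadratically. This way of deriving estimates from Liouville theorems is due to Simon~\cite{Si}. We cut off the small scales as in Serra~\cite{Se}, so that no a priori regularity of the gradient is needed.

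The main new ingredient is that such a solution $v$ factors through $G/[G,G]=\R^m$ (Theorem~\ref{thm:Liouville}). Comparing a solution with its translates is a classical device, used by Margulis~\cite{Mar} on nilpotent groups and by Moser-Struwe~\cite{MS} for periodic equations. It usually relies on a Harnack inequality or a strong maximum principle, and neither is known for the difference of two $p$-harmonic functions. We use a counting argument instead. If $z$ is a central commutator, then $v(zx)-v(x)$ has small averages along the powers of $z$. Hence each unit ball on which this difference exceeds a given positive level costs a definite amount of energy. It follows that, on raising the level slightly, a weighted count of such balls within distance $R$ of the origin drops by a factor of order $R$. Since $G$ has polynomial growth, no ball is left after finitely many steps.

The sections are arranged in the following way. In Section~\ref{sec:def}, we introduce the equations and state the known results that we use. In Section~\ref{sec:priv}, we set up privileged coordinates and measure the distance of a function to affine functions. In Section~\ref{sec:shift}, we prove estimates that are stable under the subtraction of an affine function. In Section~\ref{sec:Liouville}, we establish the Liouville theorem. In Section~\ref{sec:blowup}, we carry out the blow-up and obtain the regularity theorem. The sharp exponents are derived in Section~\ref{sec:sharp}.

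\section{Quasilinear Subelliptic Equations. Definitions and Examples}\label{sec:def}
In this section, we fix the class of equations and collect the facts about H\"ormander systems and Euclidean equations on which the paper relies.

\subsection{H\"ormander systems}
Let $\Omega\subset\R^n$ be a connected open set, equipped with a measure $\mu$ with smooth positive density.

\begin{definition}
A \emph{H\"ormander system} on $\Omega$ is a family $X=(X_1,\ldots,X_m)$, $m\geq2$, of smooth vector fields which, together with their iterated brackets, span the tangent space at each point.
\end{definition}

A horizontal curve is a solution of $\dot c=\sum\xi_j(s)X_j(c)$ with $\xi\in L^\infty$, and its length is $\int|\xi(s)|ds$. We denote by $d$ the resulting distance and by $B(a,t)$ its open balls. We let $W^{1,p}_{X,\loc}$ be the space of functions $u\in L^p_\loc$ whose distributional derivatives $X_ju$ lie in $L^p_\loc$. Smooth functions are locally dense in this space, the usual product and truncation rules hold, and a function $\eta$ which is $L$-Lipschitz for $d$ satisfies $|X\eta|\leq L$ (see~\cite[\S11]{HK}).

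\begin{proposition}[\cite{NSW,Je,FLW}]\label{prop:PI}
For every compact set $K\subset\Omega$ there are $t_1>0$, $C_1\geq1$ and $\kappa>1$ with the following property. If $B=B(a,t)$ with $a\in K$ and $t\leq t_1$, then $B(a,2t)$ is relatively compact and
\begin{equation}\label{eq:PI}
 \mu(B(a,2t))\leq C_1\mu(B),\qquad
 \biggl(\fint_B|v-v_B|^\kappa d\mu\biggr)^{\frac1\kappa}\leq C_1t\fint_B|Xv|\,d\mu,
\end{equation}
for every $v$ of class $W^{1,1}_{X,\loc}$ near $\overline B$. Here $v_B$ is the mean of $v$ over $B$.
\end{proposition}

\begin{remark}\label{rmk:PI}
The constants $C_1$ and $\kappa$ are not affected by a change of coordinates, nor by multiplying $X$ or $\mu$ by a positive constant.
\end{remark}

\begin{example}\label{ex:Carnot}
Let $G$ be a Carnot group of rank $m$ and step $r$. That is, $G$ is a simply connected nilpotent Lie group whose Lie algebra has a grading $\fg_1\oplus\cdots\oplus\fg_r$ and is generated by $\fg_1$, with $\dim\fg_1=m$. Choose a basis of left-invariant vector fields $Y_j\in\fg_{w_j}$, $j=1,\ldots,N$, with $w_1\leq\cdots\leq w_N$. We identify $G$ with $\R^N$ by the exponential map and use the Lebesgue measure. Then $Y=(Y_1,\ldots,Y_m)$ is a H\"ormander system. Its distance $d_G$ is left-invariant and is homogeneous under the dilations $\delta_t(x)=(t^{w_1}x_1,\ldots,t^{w_N}x_N)$. Therefore, \eqref{eq:PI} holds on all balls, and a ball of radius $R$ has volume $cR^Q$, where $Q=\sum w_j$. We set
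\begin{equation*}
 \|x\|=d_G(0,x),\qquad \pi(x)=(x_1,\ldots,x_m).
\end{equation*}
The map $\pi:G\to\R^m$ is a homomorphism with kernel $[G,G]$. For $j\leq m$ we have $Y_j=\partial_j+\sum_{l>m}b_{jl}\partial_l$, where $b_{jl}$ does not depend on $x_l$. In particular, $Y_j$ is divergence-free.
\end{example}

\subsection{Equations of $p$-Laplace type}
Let $p\in(1,\infty)$, $\Lambda\geq1$, $\sigma\geq0$ and $\gamma\in(0,1]$.

\begin{definition}
The class $\sA(p,\Lambda,\sigma)$ consists of the maps $A:\R^m\to\R^m$ with $A(0)=0$ such that, for all $\xi\neq\xi'$,
\begin{align}
 \ip{A(\xi)-A(\xi')}{\xi-\xi'}&\geq\Lambda^{-1}(\sigma+|\xi|+|\xi'|)^{p-2}|\xi-\xi'|^2,\label{eq:A1}\\
 |A(\xi)-A(\xi')|&\leq\Lambda(\sigma+|\xi|+|\xi'|)^{p-2}|\xi-\xi'|.\label{eq:A2}
\end{align}
A map $A:\Omega\times\R^m\to\R^m$ is \emph{admissible} when $A(x,\cdot)\in\sA(p,\Lambda,\sigma)$ for all $x$, and
\begin{equation}\label{eq:A3}
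 |A(x,\xi)-A(x',\xi)|\leq\Lambda\, d(x,x')^\gamma(\sigma+|\xi|)^{p-1}.
\end{equation}
\end{definition}

\begin{example}
The map $A_p(\xi)=|\xi|^{p-2}\xi$ is admissible with $\sigma=0$, $\gamma=1$ and $\Lambda=\Lambda(p)$.
\end{example}

\begin{definition}
Let $A$ be admissible and $f\in L^\infty(\Omega)$. A \emph{solution} with data $(A,f)$ is a continuous function $u\in W^{1,p}_{X,\loc}$ such that
\begin{equation}\label{eq:PDE}
 \int\ip{A(x,Xu)}{X\varphi}\,d\mu=\int f\varphi\,d\mu\qquad\text{for all $\varphi\in C_c^\infty(\Omega)$}.
\end{equation}
When $f=0$ we say that $u$ is \emph{$A$-harmonic}, or \emph{$p$-harmonic} if $A=A_p$.
\end{definition}

\begin{remark}
Continuity is not a restriction, since every weak solution has a continuous representative~\cite{CDG}. By density, \eqref{eq:PDE} holds for all compactly supported $\varphi\in W^{1,p}_{X,\loc}$.
\end{remark}

\begin{remark}\label{rmk:scaling}
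For $\theta>0$, the function $u/\theta$ is a solution with data $(\theta^{1-p}A(x,\theta\xi),\theta^{1-p}f)$. This replaces $\sigma$ by $\sigma/\theta$, keeps $p$, $\Lambda$, $\gamma$, and leaves $A_p$ unchanged.
\end{remark}

\begin{lemma}\label{lem:lift}
Let $V$ be an open ball in a Euclidean space. On $\Omega\times V$, with the measure $\mu\otimes dy$, consider smooth vector fields
\begin{equation}\label{eq:triangular}
 \tilde X_j=X_j+\sum_l b_{jl}(x,y)\partial_{y_l},\qquad\text{where $\partial_{y_l}b_{jl}=0$}.
\end{equation}
Then $u(x)$ is a solution for $X$ with data $(A,f)$ if and only if $\tilde u(x,y)=u(x)$ is a solution for $\tilde X$ with the same data. In this case $\tilde X\tilde u=Xu$.
\end{lemma}
\begin{proof}
For $\varphi\in C_c^\infty(\Omega\times V)$ set $\overline\varphi=\int\varphi\,dy$. Every test function on $\Omega$ is of this form. By~\eqref{eq:triangular} we have $\int\tilde X_j\varphi\,dy=X_j\overline\varphi$, and $\tilde X_j$ has the same divergence as $X_j$. Thus $\tilde X\tilde u=Xu$ as distributions, and~\eqref{eq:PDE} for $(\tilde u,\varphi)$ is the same identity as~\eqref{eq:PDE} for $(u,\overline\varphi)$.
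\end{proof}

\subsection{The Euclidean case}
On $\R^m$ we use the system $(\partial_1,\ldots,\partial_m)$ and the Lebesgue measure. We denote by $[\,\cdot\,]_{\alpha,K}$ the $\alpha$-H\"older semi-norm on a set $K$.

\begin{proposition}[\cite{DB,To}]\label{prop:Euclid}
There are $\alpha_E=\alpha_E(m,p,\Lambda)\in(0,1)$ and $C=C(m,p,\Lambda)$ such that, if $A\in\sA(p,\Lambda,\sigma)$ and $h$ is a bounded $A$-harmonic function on a ball $B_R\subset\R^m$, then
\begin{equation*}
 \sup_{B_{R/2}}|\nabla h|+R^{\alpha_E}[\nabla h]_{\alpha_E,B_{R/2}}\leq C\Bigl(\sigma+R^{-1}\sup_{B_R}|h|\Bigr).
\end{equation*}
\end{proposition}

\begin{remark}
Scaling reduces this statement to the case $R=1$, $|h|\leq1$, $\sigma\leq1$. The references assume that $A$ is $C^1$ off the origin, but their constants depend only on $m,p,\Lambda$. That assumption is removed in the usual way. Up to an additive constant, the mollification of $A$ at scale $\epsilon$ lies in $\sA(p,C\Lambda,\sigma+\epsilon)$, and by monotonicity the corresponding solutions with boundary values $h$ on a smaller ball converge to $h$.
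\end{remark}

\begin{definition}
A number $\alpha\in(0,1)$ is a \emph{Liouville exponent} of $A\in\sA(p,\Lambda,\sigma)$ when every $A$-harmonic function $h$ on $\R^m$ with $|h(y)|\leq C(1+|y|)^{1+\alpha}$ is affine.
\end{definition}

\begin{remark}\label{rmk:Liouville-exponent}
Letting $R\to\infty$ in Proposition~\ref{prop:Euclid} shows that every $\alpha<\alpha_E(m,p,\Lambda)$ is a Liouville exponent of $A$. If $A$ is linear and positive definite, then so is every $\alpha\in(0,1)$.
\end{remark}

\section{Privileged Coordinates and Affine Approximation}\label{sec:priv}
In this section, we describe the rescalings that will be used in the blow-up. We then use the coordinates of weight~1 to define affine functions near each point.

\subsection{Free systems}
A system of $m$ vector fields on an open set $M\subset\R^N$ is called \emph{free of step $r$} when its brackets of length at most $r$ span $TM$, and $N$ is the dimension of the free nilpotent Lie algebra $\fg$ of step $r$ on $m$ generators. The following lifting theorem will reduce matters to such systems.

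\begin{proposition}[{\cite[Theorem~4]{RS}}, \cite{HM}]\label{prop:RS}
Let $X$ be a H\"ormander system and $x_0\in\Omega$. After shrinking $\Omega$ around $x_0$, there are a ball $V$ centered at $0$ and a free system $\tilde X$ on $\Omega\times V$ of the form~\eqref{eq:triangular}. In fact, $b_{jl}$ depends only on $x,y_1,\ldots,y_{l-1}$.
\end{proposition}

For the rest of this section $X$ is a free system on $M$, and $G$ is the Carnot group with Lie algebra $\fg$. We choose the basis $Y_1,\ldots,Y_N$ of $\fg$ among the iterated brackets of the generators. The same brackets of $X_1,\ldots,X_m$ form a frame $X_1,\ldots,X_N$ of $TM$. For $a\in M$ and $x\in G$ small, set
\begin{equation*}
 \Phi_a(x)=\exp(x_1X_1+\cdots+x_NX_N)(a).
\end{equation*}
These canonical coordinates of the first kind are privileged coordinates at $a$, and so the rescaled vector fields have a limit in the $C^\infty$-topology (see~\cite[Theorem~5.6 and Proposition~7.5]{CP}). We need this statement uniformly in $a$. By~\cite[Theorem~5]{RS}, for $j\leq m$ we have $\Phi_a^*X_j-Y_j=\sum_l c_{jl}(a,x)\partial_l$, where $c_{jl}$ is smooth in $(a,x)$ and its Taylor series at $x=0$ contains only monomials of weight at least $w_l$. By Taylor's formula $t^{1-w_l}c_{jl}(a,\delta_tx)=O(t)$ together with all its $x$-derivatives. Taking brackets we get, for $j=1,\ldots,N$,
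\begin{equation}\label{eq:nilpotent}
 t^{w_j}(\Phi_a\circ\delta_t)^*X_j=Y_j+O(t)\qquad\text{in $C^\infty_\loc(G)$, locally uniformly in $a$}.
\end{equation}

Fix $a_0\in M$. We choose $t_0\in(0,1]$ so small that $U^*=B(a_0,10t_0)$ is relatively compact, that $\Phi_a^{-1}(x)$ is defined and smooth for $(a,x)$ near the closure of $U^*\times U^*$, and that Proposition~\ref{prop:PI} applies to centers in $U^*$ and radii $t\leq t_0$. By the ball-box theorem~\cite{NSW} we may also assume that
\begin{equation}\label{eq:ballbox}
 C^{-1}\|\Phi_a^{-1}(x)\|\leq d(a,x)\leq C\|\Phi_a^{-1}(x)\|\qquad\text{for all $a,x\in U^*$}.
\end{equation}
We set $U=B(a_0,t_0)$.

Given sequences $a_k\in U$ and $t_k\to0^+$, define
\begin{equation}\label{eq:rescaled}
 \Psi_k=\Phi_{a_k}\circ\delta_{t_k},\qquad X^k_j=t_k^{w_j}\Psi_k^*X_j,\qquad d_k(x,x')=t_k^{-1}d(\Psi_k(x),\Psi_k(x')).
\end{equation}
We write $X^k=(X_1^k,\ldots,X_m^k)$ and let $\mu_k$ be the multiple of $\Psi_k^*\mu$ with density $1$ at the origin. On any compact subset of $G$ these objects are defined for large $k$.

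\begin{lemma}\label{lem:convergence}
In $C^\infty_\loc(G)$ we have $X_j^k\to Y_j$, and the density of $\mu_k$ tends to $1$. Moreover,
\begin{equation}\label{eq:dk}
 C^{-1}\|x\|\leq d_k(0,x)\leq C\|x\|,\qquad d_k(b,x)\leq Cd_G(b,x)+o(1),
\end{equation}
where $C$ is the constant of~\eqref{eq:ballbox} and the term $o(1)$ is uniform for $b,x$ in a compact set.
\end{lemma}
\begin{proof}
The convergence of the vector fields is~\eqref{eq:nilpotent}, that of the densities follows from the smoothness of $\Phi$, and the first part of~\eqref{eq:dk} is~\eqref{eq:ballbox}. Set $T_k(b,y)=\exp(\sum y_jX_j^k)(b)$. Then $\Psi_k(T_k(b,y))=\Phi_{\Psi_k(b)}(\delta_{t_k}y)$, and so $d_k(b,T_k(b,y))\leq C\|y\|$. The maps $(b,y)\mapsto(b,T_k(b,y))$ converge in $C^1_\loc$ to the diffeomorphism $(b,y)\mapsto(b,by)$ of $G\times G$. Therefore, for $(b,x)$ in a compact set and $k$ large, we have $x=T_k(b,y_k)$ with $y_k\to b^{-1}x$ uniformly. This gives the second part of~\eqref{eq:dk}.
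\end{proof}

\subsection{Affine approximation}
For $a\in U^*$ set $\pi_a=\pi\circ\Phi_a^{-1}:U^*\to\R^m$. We have $\pi_a(a)=0$, and $X_j\pi_a(a)$ is the $j$-th basis vector $e_j$ of $\R^m$. Since $|x-a|\leq Cd(a,x)$, it follows that
\begin{equation}\label{eq:pi1}
 |\pi_a(x)|\leq Cd(a,x),\qquad |X_j\pi_a(x)-e_j|\leq Cd(a,x),\quad j=1,\ldots,m.
\end{equation}
Integrating along an almost minimizing curve from $b$ to $x$ we obtain, for $a,b,x\in B(a_0,2t_0)$,
\begin{equation}\label{eq:pi2}
 |\pi_a(x)-\pi_a(b)-\pi_b(x)|\leq C\bigl(d(a,b)+d(b,x)\bigr)d(b,x).
\end{equation}
Let $a\in U$ and $t\leq t_0$. If $y\in\R^m$ and $|y|<t$, then $\Phi_a(y,0)\in B(a,t)$. Thus, for $c\in\R$ and $\xi\in\R^m$,
\begin{equation}\label{eq:pi3}
 |c|+t|\xi|\leq\sup_{B(a,t)}|c+\ip\xi{\pi_a}|.
\end{equation}

\begin{definition}
A function $c+\ip\xi{\pi_a}$ is called \emph{affine at $a$}, and $\xi$ is its \emph{slope}. The \emph{excess} of a bounded function $u$ on $B(a,t)$ is
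\begin{equation*}
 e(u;a,t)=\min_{c,\xi}\sup_{B(a,t)}|u-c-\ip\xi{\pi_a}|.
\end{equation*}
Any minimizer is called a \emph{best affine approximation} of $u$ on $B(a,t)$.
\end{definition}

\begin{lemma}\label{lem:dyadic}
Let $\alpha\in(0,1)$, $a\in U$ and $0<t\leq T\leq t_0$. Assume that $e(u;a,s)\leq Ks^{1+\alpha}$ for all $s\in[t,T]$. Let $\ell_s=c_s+\ip{\xi_s}{\pi_a}$ be a best affine approximation of $u$ on $B(a,s)$. Then, for $s\in[t,T]$,
\begin{equation*}
 |\xi_t-\xi_s|\leq CKs^\alpha,\qquad \sup_{B(a,s)}|u-\ell_t|\leq CKs^{1+\alpha},\qquad
 |\xi_s|\leq\frac2T\sup_{B(a,T)}|u|+CKT^\alpha,
\end{equation*}
where $C$ does not depend on $u,a,t,T,K$.
\end{lemma}
\begin{proof}
If $s,s'\in[t,T]$ and $s\leq s'\leq2s$, then $|\ell_s-\ell_{s'}|\leq5Ks^{1+\alpha}$ on $B(a,s)$. By~\eqref{eq:pi3} we get $|c_s-c_{s'}|+s|\xi_s-\xi_{s'}|\leq5Ks^{1+\alpha}$. Summing over dyadic scales and using~\eqref{eq:pi1} gives the first two inequalities. The third one follows as well, since $T|\xi_T|\leq2\sup_{B(a,T)}|u|$ by~\eqref{eq:pi3}.
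\end{proof}

\begin{remark}\label{rmk:group-excess}
On any Carnot group we have $\Phi_a(x)=ax$ and $\pi_a=\pi-\pi(a)$. The affine functions are then the functions $c+\ip\xi\pi$, whatever the base point. We denote the excess by $e_G$. In this case~\eqref{eq:pi3} and Lemma~\ref{lem:dyadic} hold for all centers and radii.
\end{remark}

\section{Uniform Estimates for Shifted Equations}\label{sec:shift}
In this section, we study the equation satisfied by the difference of a solution and an affine function. The slope may be arbitrarily large, and so the estimates must not depend on it. We use shifted growth functions as in Diening-Ettwein~\cite{DE}, and De Giorgi's method in the spirit of Lieberman~\cite{Li}.

\subsection{Shifted operators}
Set $q=\min\{p,2\}$ and $\bar q=\max\{p,2\}$, and denote conjugate exponents by primes. For $\nu\geq0$ and $s\geq0$ define
\begin{equation*}
 g_\nu(s)=\left(\frac{\nu+s}{\nu+1}\right)^{p-2}s,\qquad \phi_\nu(s)=sg_\nu(s),
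\end{equation*}
with $g_0(0)=0$. Then $g_\nu(1)=1$ and
\begin{equation}\label{eq:g1}
 \lambda^{q-1}g_\nu(s)\leq g_\nu(\lambda s)\leq\lambda^{\bar q-1}g_\nu(s)\qquad\text{for all $\lambda\geq1$}.
\end{equation}
In particular, $g_\nu$ is increasing, and we have
\begin{equation}\label{eq:g2}
 s^q\leq1+\phi_\nu(s),\qquad g_\nu(1+s)\leq g_\nu(1+s)^{\bar q'}\leq\phi_\nu(1+s)\leq2^{\bar q}\bigl(1+\phi_\nu(s)\bigr).
\end{equation}

\begin{definition}
Let $A\in\sA(p,\Lambda,\sigma)$ and $\xi\in\R^m$, and set $\nu=\sigma+|\xi|$. The \emph{shift} of $A$ at $\xi$ is the map
\begin{equation*}
 \hat A(\zeta)=(1+\nu)^{2-p}\bigl(A(\xi+\zeta)-A(\xi)\bigr).
\end{equation*}
We call $\nu$ the \emph{size} of the shift.
\end{definition}

The ratio of $\sigma+|\xi|+|\xi+\zeta|$ to $\nu+|\zeta|$ lies in $[\frac12,2]$. Hence, with $\Lambda_1=2^{|p-2|}\Lambda$,
\begin{equation}\label{eq:shift}
 |\hat A(\zeta)|\leq\Lambda_1g_\nu(|\zeta|),\qquad \ip{\hat A(\zeta)}\zeta\geq\Lambda_1^{-1}\phi_\nu(|\zeta|).
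\end{equation}

\begin{lemma}\label{lem:limit-shift}
Let $\hat A_k$ be a shift of size $\nu_k$ of $A_k\in\sA(p,\Lambda,\sigma_k)$. Along a subsequence, $\hat A_k$ converges locally uniformly to a map $\hat A$, and one of the following holds:
\begin{enumerate}
\item[(a)] $\nu_k$ is bounded, and $\hat A$ is a shift of some $A_\infty\in\sA(p,\Lambda,\sigma_\infty)$ with $\sigma_\infty\geq0$.
\item[(b)] $\nu_k\to\infty$, and $\hat A\in\sA(2,\Lambda_1,0)$.
\end{enumerate}
If $A_k=A_p$ and $\sigma_k=0$ for all $k$, then $A_\infty=A_p$ in case (a), and $\hat A$ is linear in case (b).
\end{lemma}
\begin{proof}
Let $\xi_k$ be the point at which $A_k$ is shifted. If $\nu_k$ is bounded, then we may assume that $\sigma_k$ and $\xi_k$ converge. By~\eqref{eq:A2} the maps $A_k$ are locally equi-H\"older, and we get (a). Suppose that $\nu_k\to\infty$. Then $\hat A_k$ satisfies~\eqref{eq:A1}--\eqref{eq:A2} at $(\zeta,\zeta')$ with the weight replaced by the $(p-2)$-th power of
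\begin{equation*}
 (1+\nu_k)^{-1}\bigl(\sigma_k+|\xi_k+\zeta|+|\xi_k+\zeta'|\bigr).
\end{equation*}
Along a subsequence this tends locally uniformly to a constant in $[1,2]$, and we get (b). If moreover $A_k=A_p$, $\sigma_k=0$ and $\xi_k/|\xi_k|\to e$, then by homogeneity $\hat A$ is the differential of $A_p$ at $e$.
\end{proof}

\subsection{Energy and oscillation estimates}
Consider a H\"ormander system $X$, a point $b$ and a radius $R\geq1$. We write $B_\rho=B(b,\rho)$. We assume that $B_{2R}$ is relatively compact and that~\eqref{eq:PI} holds on $B_\rho$ for all $\rho\leq2R$.

\begin{lemma}\label{lem:DeGiorgi}
Let $\nu\geq0$ and $L\geq1$. On a neighborhood of $\overline{B_{2R}}$, let $v\in W^{1,p}_{X,\loc}$ be continuous, and let $F$ and $h$ be measurable and such that
\begin{equation}\label{eq:structure}
 |v|\leq L,\qquad |h|\leq L,\qquad |F|\leq Lg_\nu(1+|Xv|),\qquad \ip F{Xv}\geq L^{-1}\phi_\nu(|Xv|)-L.
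\end{equation}
Assume that $\int\ip F{X\varphi}d\mu=\int h\varphi\,d\mu$ for all test functions $\varphi$ on that neighborhood. Then
\begin{equation*}
 \fint_{B_R}\phi_\nu(|Xv|)\,d\mu\leq C,\qquad \osc_{B_\rho}v\leq C\rho^\beta\quad\text{for $\rho\leq R$},
\end{equation*}
where $C$ and $\beta>0$ depend only on $p,L,R,C_1,\kappa$. In particular, they do not depend on $\nu$.
\end{lemma}
\begin{proof}
We drop the index $\nu$ and set $s=|Xv|$ and $E(l,\rho)=B_\rho\cap\{v>l\}$. Let $l\in\R$ and $0<\rho'<\rho\leq2R$. Choose $H\geq\rho$ such that $v-l\leq H$ on $B_\rho$, and set $S=H/(\rho-\rho')\geq1$. Let $\eta$ be a cut-off function supported in $B_\rho$, equal to $1$ on $B_{\rho'}$, with $0\leq\eta\leq1$ and $|X\eta|\leq2/(\rho-\rho')$. Testing with $\eta^{\bar q}(v-l)_+$ and using $H\leq2RS\leq2R\phi(S)$ we get
\begin{equation*}
 \int_{E(l,\rho)}\eta^{\bar q}\phi(s)\,d\mu\leq C\int_{E(l,\rho)}\bigl(\eta^{\bar q-1}Sg(1+s)+\phi(S)\bigr)d\mu.
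\end{equation*}
Let $\epsilon\in(0,1)$. Where $\epsilon\eta s\geq S$ we have $s\geq1$, and so $\eta^{\bar q-1}Sg(1+s)\leq C\epsilon\eta^{\bar q}\phi(s)$. At the other points with $\eta>0$ we have $1+s\leq2S/(\epsilon\eta)$, and so~\eqref{eq:g1} gives $\eta^{\bar q-1}Sg(1+s)\leq(2/\epsilon)^{\bar q-1}\phi(S)$. Taking $\epsilon$ small we obtain
\begin{equation*}
 \int_{E(l,\rho')}\phi(s)\,d\mu\leq C\phi(S)\mu(E(l,\rho)).
\end{equation*}
For $l=-L-1$, $\rho=2R$ and $\rho'=R$ this is the first assertion. Moreover, \eqref{eq:g1} implies that $(s/S)^q\leq1+\phi(s)/\phi(S)$. Thus,
\begin{equation}\label{eq:Caccioppoli}
 \int_{E(l,\rho')}|Xv|^qd\mu\leq C\left(\frac H{\rho-\rho'}\right)^q\mu(E(l,\rho)).
\end{equation}

Let $\rho\leq R$, and let $\overline v$ and $\Theta$ be the supremum and the oscillation of $v$ on $B_{2\rho}$. Changing the signs of $v,F,h$ if needed, we may assume that $v\leq\overline v-\Theta/2$ on at least half of $B_\rho$. Let $J\geq2$ be an integer to be chosen, and suppose that $2^{-J}\Theta\geq2\rho$. Set $l_j=\overline v-2^{-j}\Theta$ and $E_j=E(l_j,\rho)$. For $1\leq j<J$, the function $\min\{(v-l_j)_+,l_{j+1}-l_j\}$ vanishes on half of $B_\rho$. We apply to it the Poincar\'e inequality, and then use~\eqref{eq:Caccioppoli} with the radii $\rho<2\rho$ and $H=2^{-j}\Theta$. This gives
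\begin{equation*}
 2^{-j}\Theta\,\mu(E_{j+1})\leq C\rho\int_{E_j\setminus E_{j+1}}|Xv|\,d\mu\leq C2^{-j}\Theta\,\mu(B_\rho)^{\frac1q}\mu(E_j\setminus E_{j+1})^{\frac1{q'}}.
\end{equation*}
Raising to the power $q'$ and summing over $j$ we get $\mu(E_J)\leq C(J-1)^{-1/q'}\mu(B_\rho)$.

Next set $H=2^{-J}\Theta$ and, for $i\geq0$,
\begin{equation*}
 \rho_i=\tfrac12(1+2^{-i})\rho,\qquad l_i'=l_J+\tfrac12(1-2^{-i})H,\qquad y_i=\mu(E(l'_i,\rho_i))/\mu(B_\rho).
\end{equation*}
Applying~\eqref{eq:PI} to $(v-l_i')_+$ on $B_{\rho_{i+1}}$, and then H\"older's inequality and~\eqref{eq:Caccioppoli}, we find that $2^{-i}Hy_{i+1}^{1/\kappa}\leq C2^iHy_i$. Thus $y_{i+1}\leq C4^{\kappa i}y_i^\kappa$, with $C$ independent of $J$. We fix $J$ so large that $y_0$ is small enough to force $y_i\to0$. Then $v\leq\overline v-H/2$ on $B_{\rho/2}$. Taking into account the case $2^{-J}\Theta<2\rho$, we have shown that
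\begin{equation*}
 \osc_{B_{\rho/2}}v\leq\max\Bigl\{(1-2^{-J-1})\osc_{B_{2\rho}}v,\ 2^{J+1}\rho\Bigr\}\qquad\text{for all $\rho\leq R$}.
\end{equation*}
The second assertion follows by iteration.
\end{proof}

\section{A Liouville Theorem on Carnot Groups}\label{sec:Liouville}
In this section, we show that entire solutions with subquadratic excess come from Euclidean space. We let $G$ be any Carnot group, $A\in\sA(p,\Lambda,\sigma)$ and $\alpha\in(0,1)$. We consider an $A$-harmonic function $v$ on $G$ such that
\begin{equation}\label{eq:growth}
 e_G(v;b,R)\leq C_0R^{1+\alpha}\qquad\text{for all $b\in G$ and $R\geq1$}.
\end{equation}
Nothing is assumed at scales $R<1$, and $Yv$ is not assumed to be locally bounded.

For $b\in G$, let $\ell_b$ be a best affine approximation of $v$ on $B(b,1)$, and let $\xi_b$ be its slope. Set
\begin{equation*}
 \nu_b=\sigma+|\xi_b|,\qquad \omega_b=(1+\nu_b)^{p-2}.
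\end{equation*}
By Lemma~\ref{lem:dyadic} and Remark~\ref{rmk:group-excess} we have
\begin{equation}\label{eq:growth2}
 \sup_{B(b,R)}|v-\ell_b|\leq CR^{1+\alpha}\qquad\text{for all $b\in G$ and $R\geq1$}.
\end{equation}
Hence $|\ell_b-\ell_0|\leq C(1+\|b\|)^2$ on $B(b,1)$. By~\eqref{eq:pi3} the same bound holds for $|\xi_b|$, and so
\begin{equation}\label{eq:omega}
 0<\omega_b\leq C(1+\|b\|)^{2|p-2|}.
\end{equation}

For $2\leq k\leq r$, let $G_k$ be the normal subgroup $\exp(\fg_k\oplus\cdots\oplus\fg_r)$, and let $G_{r+1}$ be trivial. In the next two lemmas we fix such a $k$ and assume that $v$ is invariant under left translations by $G_{k+1}$. We also fix $z\in\exp(\fg_k)$ and set
\begin{equation*}
 v_z(x)=v(zx),\qquad \psi=v_z-v.
\end{equation*}
The constants may depend on $v$ and $z$, but never on the point $b$.

\begin{lemma}\label{lem:psi}
The following hold.
\begin{enumerate}
\item[(i)] The function $\psi$ is bounded and uniformly continuous on $(G,d_G)$.
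\item[(ii)] For every $D\geq1$ there is $C_D$ such that, for all $b\in G$,
\begin{equation*}
 \int_{B(b,D)}\bigl(|Yv-\xi_b|+|Yv_z-\xi_b|\bigr)^q\leq C_D,\qquad \int_{B(b,D)}|A(Yv_z)-A(Yv)|\leq C_D\,\omega_b.
\end{equation*}
\item[(iii)] For every $\epsilon>0$ there is $D\geq2$ such that each ball $B(b,D-1)$ contains a point at which $\psi\leq\epsilon$.
\end{enumerate}
\end{lemma}
\begin{proof}
By left-invariance $v_z$ is $A$-harmonic. Since $zxz^{-1}x^{-1}\in G_{k+1}$, we also have $v_z(x)=v(xz)$. Moreover, $\ell_b(xz)=\ell_b(x)$ and $d_G(x,xz)=\|z\|$. Therefore, by~\eqref{eq:growth2} both $v-\ell_b$ and $v_z-\ell_b$ are bounded on $B(b,3D)$, uniformly in $b$. Both functions solve the equation associated with the shift of $A$ at $\xi_b$, because $Y\ell_b=\xi_b$ and the vector fields $Y_j$ are divergence-free. In view of~\eqref{eq:shift}, Lemma~\ref{lem:DeGiorgi} applies to them with $\nu=\nu_b$, $R=D$, $h=0$, and $L$ independent of $b$. As $\psi$ is their difference, the oscillation estimate gives (i). The energy estimate, together with~\eqref{eq:g2} and~\eqref{eq:shift}, gives (ii).

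For $j\geq1$ we have $z^j=\delta_{j^{1/k}}(z)$, and so $d_G(b,bz^j)=j^{1/k}\|z\|$. Since $\ell_b(bz^j)=\ell_b(b)$, it follows from~\eqref{eq:growth2} that
\begin{equation*}
 \frac1j\sum_{0\leq i<j}\psi(bz^i)=\frac{v(bz^j)-v(b)}j\leq Cj^{\frac{1+\alpha}k-1}.
\end{equation*}
As $1+\alpha<2\leq k$, the right-hand side is at most $\epsilon$ for some $j$ independent of $b$. This proves (iii) with $D=2+j^{1/k}\|z\|$.
\end{proof}

\begin{lemma}\label{lem:counting}
We have $\psi\leq0$ on $G$.
\end{lemma}
\begin{proof}
Suppose that $\psi(x_0)>0$. Fix an integer $J>Q+2|p-2|$ and set $\epsilon=\psi(x_0)/(2J+3)$. Let $D$ be given by Lemma~\ref{lem:psi}(iii). Choose $\rho\in(0,1)$ such that $\psi$ oscillates by at most $\epsilon$ on every ball of radius $\rho$. Let $\Gamma\subset G$ be a maximal set of points at mutual distance at least $1$. The balls $B(b,1)$, $b\in\Gamma$, cover $G$, and the balls $B(b,D)$ have bounded overlap. Define
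\begin{equation*}
 \cN(\lambda,R)=\sum\Bigl\{\omega_b;\ b\in\Gamma,\ \|b\|<R,\ \sup_{B(b,1)}\psi>\lambda\Bigr\}.
\end{equation*}

\begin{claim}
There is $C$ such that, for all $\lambda\geq2\epsilon$ and $R\geq D$,
\begin{equation}\label{eq:counting}
 \cN(\lambda+2\epsilon,R)\leq CR^{-1}\cN(\lambda,4R).
\end{equation}
\end{claim}
\begin{proof}[Proof of the claim]
Set $\cE=\ip{A(Yv_z)-A(Yv)}{Y\psi}$, which is non-negative by~\eqref{eq:A1}. Let $b\in\Gamma$ be such that $\sup_{B(b,1)}\psi>\lambda+2\epsilon$. Then $B(b,D)$ contains a ball of radius $\rho$ on which $(\psi-\lambda)_+\geq\epsilon$. By the choice of $D$ it also contains a ball of radius $\rho$ on which $(\psi-\lambda)_+=0$. The Poincar\'e inequality thus gives
\begin{equation*}
 \int_{B(b,D)\cap\{\psi>\lambda\}}|Y\psi|\geq c,
\end{equation*}
with $c>0$ independent of $b$ and $\lambda$. Set $s=|Yv-\xi_b|+|Yv_z-\xi_b|$, so that $|Y\psi|\leq s$, and let $\tau\in(0,1)$. The set $\{|Y\psi|<\tau\}$ contributes at most $C\tau$ to this integral. By Lemma~\ref{lem:psi}(ii) the set $\{s>\tau^{-1}\}$ contributes at most $C\tau^{q-1}$. We fix $\tau$, independently of $b$ and $\lambda$, so that these contributions add up to at most $c/2$. On the remaining set we have
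\begin{equation*}
 \max\{\tau,\nu_b-\tau^{-1}\}\leq\sigma+|Yv|+|Yv_z|\leq2\nu_b+\tau^{-1}.
\end{equation*}
Thus $\sigma+|Yv|+|Yv_z|$ is comparable to $1+\nu_b$ there, and~\eqref{eq:A1} gives $\cE\geq c'\omega_b|Y\psi|$. Hence
\begin{equation}\label{eq:lower}
 \int_{B(b,D)\cap\{\psi>\lambda\}}\cE\geq c''\omega_b.
\end{equation}

Let $\eta\geq0$ be supported in $B(0,3R)$ and equal to $1$ on $B(0,2R)$, with $|Y\eta|\leq2/R$. We test the equations of $v_z$ and $v$ with $\eta(\psi-\lambda)_+$ and subtract. Since $\psi$ is bounded, this gives
\begin{equation}\label{eq:upper}
 \int_{B(0,2R)\cap\{\psi>\lambda\}}\cE\leq\frac CR\int_{B(0,3R)\cap\{\psi>\lambda\}}|A(Yv_z)-A(Yv)|\leq\frac CR\,\cN(\lambda,4R).
\end{equation}
In the last step we covered the domain of integration by the unit balls counted in $\cN(\lambda,4R)$ and used Lemma~\ref{lem:psi}(ii). If $\|b\|<R$, then $B(b,D)\subset B(0,2R)$. Summing~\eqref{eq:lower} over $b$ and comparing with~\eqref{eq:upper} proves the claim.
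\end{proof}

By~\eqref{eq:omega} we have $\cN(\lambda,R)\leq CR^{Q+2|p-2|}$ for $R\geq1$. Applying~\eqref{eq:counting} $J$ times we obtain
\begin{equation*}
 \cN\bigl((2J+2)\epsilon,R\bigr)\leq CR^{-J}\cN(2\epsilon,4^JR)\leq CR^{Q+2|p-2|-J}.
\end{equation*}
The right-hand side tends to $0$ as $R\to\infty$. The left-hand side is non-decreasing in $R$, and it is positive for large $R$ because $\psi(x_0)>(2J+2)\epsilon$. This contradiction proves the lemma.
\end{proof}

The two lemmas allow us to remove the layers of $G$ one at a time.

\begin{theorem}\label{thm:Liouville}
Let $G$ be a Carnot group of rank $m$, let $A\in\sA(p,\Lambda,\sigma)$, and let $v$ be an $A$-harmonic function on $G$ satisfying~\eqref{eq:growth} with $\alpha\in(0,1)$. Then $v=h\circ\pi$, where $h$ is $A$-harmonic on $\R^m$. If $\alpha$ is a Liouville exponent of $A$, then $v$ is affine.
\end{theorem}
\begin{proof}
Suppose that $v$ is invariant under $G_{k+1}$, where $2\leq k\leq r$. Applying Lemma~\ref{lem:counting} to $z$ and $z^{-1}$ shows that $v(zx)=v(x)$ for all $z\in\exp(\fg_k)$. Thus $v$ is invariant under $G_k$. By descending induction $v$ is invariant under $G_2=\ker\pi$, and so $v=h\circ\pi$. By Example~\ref{ex:Carnot} and Lemma~\ref{lem:lift} the function $h$ is $A$-harmonic. Finally, since $\|(y,0)\|\leq|y|$, we deduce from~\eqref{eq:growth2} that $|h(y)|\leq C(1+|y|)^{1+\alpha}$.
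\end{proof}

\begin{remark}
The theorem fails for $\alpha=1$. On the first Heisenberg group the central coordinate is $p$-harmonic for every $p$, and its excess on any ball of radius $R$ is $cR^2$.
\end{remark}

\section{H\"older Continuity of the Horizontal Gradient}\label{sec:blowup}
In this section, we combine the nilpotent approximation with Theorem~\ref{thm:Liouville} to prove the regularity theorem. We fix $p,\Lambda,\gamma$ and set
\begin{equation*}
 \alpha_0=\alpha_0(m,p,\Lambda)=\min\bigl\{\alpha_E(m,p,\Lambda),\ \alpha_E(m,2,\Lambda_1)\bigr\}.
\end{equation*}
We also fix $\alpha\in(0,1)$ and work in one of the following two settings:
\begin{enumerate}
\item[(I)] $A$ is any admissible map, and $\alpha<\min\{\alpha_0,\gamma\}$.
\item[(II)] $A=A_p$, $\sigma=0$, $\gamma=1$, and $\alpha$ is a Liouville exponent of $A_p$ on $\R^m$.
\end{enumerate}
In both settings we require that $f=0$ when $\alpha(p-1)>1$. We call a solution \emph{normalized} when $|u|\leq1$, $|f|\leq1$ and $\sigma\leq1$.

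\subsection{Anisotropic blow-up}
Let $X$ be a free system on $M$. We use the notation of Section~\ref{sec:priv}, and for $a\in U$ we set $\varrho(a)=t_0-d(a_0,a)$. For a normalized solution $u$ and $\tau\in(0,t_0)$, define
\begin{equation*}
 K(u,\tau)=\sup\Bigl\{\bigl(\varrho(a)/t\bigr)^{1+\alpha}e(u;a,t);\ a\in U,\ \tau\leq t\leq\varrho(a)\Bigr\}.
\end{equation*}
This is finite, since $e(u;a,t)\leq1$. Our goal is to bound it independently of $u$, of its data, and of $\tau$.

Throughout this subsection we assume that there is no such bound. Thus there are normalized solutions $u_k$, with data $(A_k,f_k)$ and parameters $\sigma_k$, and numbers $\tau_k$ such that $K_k=K(u_k,\tau_k)\to\infty$. Choose $(a_k,t_k)$ at which at least half of the supremum is attained, and set
\begin{equation*}
 \varrho_k=\varrho(a_k),\qquad M_k=K_k\varrho_k^{-1-\alpha},\qquad \theta_k=M_kt_k^\alpha.
\end{equation*}
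As the excess is at most $1$, we have $\varrho_k/t_k\to\infty$, and so $t_k\to0$. We also have $M_k\geq K_k/\varrho_k\to\infty$. On $B(a_k,\varrho_k/2)$ we have $\varrho\geq\varrho_k/2$. Therefore,
\begin{gather}
 e(u_k;a_k,t_k)\geq\tfrac12\theta_kt_k,\label{eq:nondegenerate}\\
 e(u_k;b,s)\leq4M_ks^{1+\alpha}\qquad\text{for $b\in B(a_k,\varrho_k/2)$ and $t_k\leq s\leq\varrho_k/2$}.\label{eq:all-scales}
\end{gather}
By Lemma~\ref{lem:dyadic}, the best affine approximations of $u_k$ on all the balls in~\eqref{eq:all-scales} have slopes bounded by $CM_k$.

Let $\ell_k$ be a best affine approximation of $u_k$ on $B(a_k,t_k)$, and let $\xi_k$ be its slope. With the notation~\eqref{eq:rescaled}, set
\begin{equation*}
 v_k=\frac{(u_k-\ell_k)\circ\Psi_k}{\theta_kt_k},\qquad P_k=\frac{(Xu_k)\circ\Psi_k-\xi_k}{\theta_k}.
\end{equation*}
By Lemma~\ref{lem:dyadic} and~\eqref{eq:dk}, the functions $v_k$ are uniformly bounded on each compact subset of $G$. Let $\hat A_k$ be the shift at $\xi_k/\theta_k$ of the map $\zeta\mapsto\theta_k^{1-p}A_k(a_k,\theta_k\zeta)$, which lies in $\sA(p,\Lambda,\sigma_k/\theta_k)$. Its size $\nu_k=(\sigma_k+|\xi_k|)/\theta_k$ satisfies
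\begin{equation}\label{eq:nu}
 1+\nu_k\leq Ct_k^{-\alpha}.
\end{equation}
We write $g_k$ and $\phi_k$ for $g_{\nu_k}$ and $\phi_{\nu_k}$. Finally, set
\begin{equation*}
 \omega_k=\theta_k^{p-1}(1+\nu_k)^{p-2},\qquad V_k=A_k(a_k,\xi_k),\qquad F_k=\omega_k^{-1}\bigl(A_k(\cdot,Xu_k)\circ\Psi_k-V_k\bigr).
\end{equation*}

\begin{lemma}\label{lem:errors}
There are functions $h_k$ such that, for all test functions $\varphi$,
\begin{equation}\label{eq:rescaled-PDE}
 \int\ip{F_k}{X^k\varphi}\,d\mu_k=\int h_k\varphi\,d\mu_k.
\end{equation}
Moreover, on each compact subset of $G$ there are constants $\epsilon_k\to0$ such that
\begin{equation}\label{eq:errors}
 |P_k-X^kv_k|\leq\epsilon_k,\qquad |F_k-\hat A_k(P_k)|\leq\epsilon_kg_k(1+|P_k|),\qquad |h_k|\leq\epsilon_k.
\end{equation}
\end{lemma}
\begin{proof}
We work on a fixed compact set, on which $d(a_k,\Psi_k(x))\leq Ct_k$. We have $P_k-X^kv_k=\theta_k^{-1}(X\ell_k-\xi_k)\circ\Psi_k$. By~\eqref{eq:pi1} and~\eqref{eq:nu} this is $O(\nu_kt_k)=O(t_k^{1-\alpha})$.

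Next, $\hat A_k(P_k)=\omega_k^{-1}(A_k(a_k,Xu_k\circ\Psi_k)-V_k)$. Hence~\eqref{eq:A3} gives
\begin{equation*}
 |F_k-\hat A_k(P_k)|\leq Ct_k^\gamma\frac{(\nu_k+1+|P_k|)^{p-1}}{(1+\nu_k)^{p-2}}\leq Ct_k^\gamma(1+\nu_k)g_k(1+|P_k|),
\end{equation*}
and $t_k^\gamma(1+\nu_k)=O(t_k^{\gamma-\alpha})$.

Integrating by parts the term with the constant vector $V_k$ in~\eqref{eq:PDE} and changing variables, we get~\eqref{eq:rescaled-PDE} with
\begin{equation*}
 h_k=t_k\omega_k^{-1}\Bigl(f_k+\sum_{j\leq m}V_{k,j}\dv_\mu X_j\Bigr)\circ\Psi_k.
\end{equation*}
As $|V_k|\leq\Lambda(\theta_k\nu_k)^{p-1}$, we have $t_k\omega_k^{-1}|V_k|\leq\Lambda t_k(1+\nu_k)\to0$. It remains to check that $t_k/\omega_k\to0$ when $\alpha(p-1)\leq1$. If $p\geq2$, then $\omega_k\geq\theta_k^{p-1}\geq M_k^{p-1}t_k$. If $p<2$, then~\eqref{eq:nu} gives $\omega_k\geq cM_k^{p-1}t_k^\alpha$. Since $M_k\to\infty$, the lemma follows.
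\end{proof}

After passing to a subsequence, we may assume that $\hat A_k\to\hat A$ as in Lemma~\ref{lem:limit-shift}. We set $\hat p=p$ in case (a) of that lemma, and $\hat p=2$ in case (b).

\begin{lemma}\label{lem:limit}
A subsequence of $v_k$ converges locally uniformly to a continuous function $v\in W^{1,\hat p}_{Y,\loc}(G)$ such that $\int\ip{\hat A(Yv)}{Y\varphi}=0$ for all $\varphi\in C_c^\infty(G)$.
\end{lemma}
\begin{proof}
On any compact set, \eqref{eq:shift} and~\eqref{eq:errors} imply that $|F_k|\leq Cg_k(1+|P_k|)$ and
\begin{equation*}
 \ip{F_k}{X^kv_k}\geq\Lambda_1^{-1}\phi_k(|P_k|)-C\epsilon_k\phi_k(1+|P_k|).
\end{equation*}
In view of~\eqref{eq:g1}--\eqref{eq:g2}, for large $k$ the conditions~\eqref{eq:structure} hold there with $L$ independent of $k$. By Remark~\ref{rmk:PI} we may apply Lemma~\ref{lem:DeGiorgi} to $(X^k,\mu_k)$ with uniform constants. Together with~\eqref{eq:dk} this shows that $\phi_k(1+|P_k|)$ is bounded in $L^1_\loc$, and that $|v_k(x)-v_k(b)|\leq C(d_G(b,x)+o(1))^\beta$ on compact sets. Hence a subsequence of $v_k$ converges locally uniformly to a continuous function $v$.

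By~\eqref{eq:g2}, $P_k$ is bounded in $L^q_\loc$ and $F_k$ is bounded in $L^{\bar q'}_\loc$. Lemma~\ref{lem:convergence} implies that $X^kv_k\to Yv$ as distributions. Thus $P_k$ and $X^kv_k$ converge weakly to $Yv$ in $L^q_\loc$. We may assume that $F_k$ has a weak limit $F$. By~\eqref{eq:rescaled-PDE} it satisfies
\begin{equation}\label{eq:F}
 \int\ip F{Y\varphi}=0\qquad\text{for all $\varphi\in C_c^\infty(G)$}.
\end{equation}

We next observe that $Yv\in L^{\hat p}_\loc$ and $F\in L^{\hat p'}_\loc$. In case (a) this is because $g_k(1+s)$ is uniformly comparable to $(1+s)^{p-1}$. In case (b), $g_k(1+s)$ is uniformly comparable to $1+s$ for $s\leq\nu_k$. Therefore, the restrictions of $P_k$ and $F_k$ to $\{|P_k|\leq\nu_k\}$ are bounded in $L^2_\loc$. Locally, the measure of the complementary set tends to $0$. As $q>1$ and $\bar q'>1$, that set does not contribute to the weak limits. This proves the observation. In particular, \eqref{eq:F} extends to compactly supported $\varphi\in W^{1,\hat p}_{Y,\loc}$.

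We identify the equation by Minty's method. Let $\chi\in C^\infty(G)$, and let $\eta\in C_c^\infty(G)$ be non-negative. Set $Z_k=P_k-X^k(v_k-\chi)$, so that $Z_k\to Y\chi$ locally uniformly. By monotonicity,
\begin{equation*}
 \int\eta\,\ip{\hat A_k(P_k)-\hat A_k(Z_k)}{X^k(v_k-\chi)}\,d\mu_k\geq0.
\end{equation*}
Replacing $\hat A_k(P_k)$ by $F_k$ causes an error of at most $C\epsilon_k\int\eta\,\phi_k(1+|P_k|)d\mu_k$, which tends to $0$. Testing~\eqref{eq:rescaled-PDE} with $\eta(v_k-\chi)$ and~\eqref{eq:F} with $\eta(v-\chi)$, we get
\begin{equation*}
 \lim_{k\to\infty}\int\eta\,\ip{F_k}{X^k(v_k-\chi)}\,d\mu_k=-\int(v-\chi)\ip F{Y\eta}=\int\eta\,\ip F{Y(v-\chi)}.
\end{equation*}
It follows that $\int\eta\,\ip{F-\hat A(Y\chi)}{Y(v-\chi)}\geq0$. Since $\hat A$ is continuous and $|\hat A(\zeta)|\leq C(1+|\zeta|)^{\hat p-1}$, this inequality extends by density to all $\chi\in W^{1,\hat p}_{Y,\loc}$. Take $\chi=v\pm\epsilon\varphi$, with $\eta=1$ on the support of $\varphi$. Dividing by $\epsilon$ and letting $\epsilon\to0^+$ gives $\int\ip{F-\hat A(Yv)}{Y\varphi}=0$. Combining this with~\eqref{eq:F} finishes the proof.
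\end{proof}

\begin{lemma}\label{lem:affine}
The limit function $v$ is affine.
\end{lemma}
\begin{proof}
We first check~\eqref{eq:growth}. Fix $b\in G$ and $R\geq1$, and set $b_k=\Psi_k(b)$. By~\eqref{eq:dk} there is $C_2\geq1$, independent of $b$ and $R$, such that $\Psi_k$ maps the ball $B(b,R)$ of $G$ into $B(b_k,C_2Rt_k)$ for large $k$. The estimate~\eqref{eq:all-scales} applies to the latter ball for large $k$. It provides $c_k'$ and $\xi_k'$, with $|\xi_k'|\leq CM_k$, such that
\begin{equation*}
 |u_k-c_k'-\ip{\xi_k'}{\pi_{b_k}}|\leq4(C_2R)^{1+\alpha}\theta_kt_k\qquad\text{on $B(b_k,C_2Rt_k)$}.
\end{equation*}
By~\eqref{eq:pi2}, replacing $\pi_{b_k}$ by $\pi_{a_k}-\pi_{a_k}(b_k)$ causes an error $O(M_kt_k^2)=o(\theta_kt_k)$. Since $\pi_{a_k}\circ\Psi_k=t_k\pi$, we obtain $e_G(v_k;b,R)\leq4(C_2R)^{1+\alpha}+o(1)$. Letting $k\to\infty$ gives~\eqref{eq:growth}.

In case (a), $\hat A$ is the shift of $A_\infty$ at some $\xi\in\R^m$, and so $v+\ip\xi\pi$ is $A_\infty$-harmonic and has the same excess as $v$. In case (b), $v$ is $\hat A$-harmonic with $\hat A\in\sA(2,\Lambda_1,0)$. In setting (I), $\alpha$ is a Liouville exponent of the relevant map by Remark~\ref{rmk:Liouville-exponent}. The same is true in setting (II), where that map is either $A_p$ or linear and positive definite. Theorem~\ref{thm:Liouville}, with $\hat p$ in place of $p$, now shows that $v$ is affine.
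\end{proof}

\subsection{The regularity theorem}
The blow-up has the following consequence.

\begin{proposition}\label{prop:decay}
Let $X$ be a free system. There is $C$ such that every normalized solution satisfies
\begin{equation*}
 e(u;a,t)\leq Ct^{1+\alpha}\qquad\text{for all $a\in B(a_0,t_0/2)$ and $0<t\leq t_0/2$}.
\end{equation*}
\end{proposition}
\begin{proof}
It is enough to show that $K(u,\tau)$ is uniformly bounded. If it is not, then by Lemma~\ref{lem:limit} and Lemma~\ref{lem:affine} a subsequence of $v_k$ converges locally uniformly to an affine function. By~\eqref{eq:ballbox} the sets $\Psi_k^{-1}(B(a_k,t_k))$ stay in a fixed compact set. As $\pi_{a_k}\circ\Psi_k=t_k\pi$, we deduce that $e(u_k;a_k,t_k)=o(\theta_kt_k)$. This contradicts~\eqref{eq:nondegenerate}.
\end{proof}

We can now state and prove the main result of the paper.

\begin{theorem}\label{thm:main}
Let $X=(X_1,\ldots,X_m)$ be any H\"ormander system on $\Omega$, let $p\in(1,\infty)$, and let $u$ be a bounded solution with data $(A,f)$. Assume that $\alpha\in(0,1)$ satisfies one of the following conditions:
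\begin{enumerate}
\item[(I)] $\alpha<\min\{\alpha_0(m,p,\Lambda),\gamma\}$.
\item[(II)] $A=A_p$, $\sigma=0$, and $\alpha$ is a Liouville exponent of $A_p$ on $\R^m$.
\end{enumerate}
If $f\neq0$, assume also that $\alpha\leq1/(p-1)$. Then $Xu$ is locally $\alpha$-H\"older continuous with respect to $d$. Moreover, for every compact set $K\subset\Omega$,
\begin{equation}\label{eq:main}
 \sup_K|Xu|+[Xu]_{\alpha,K}\leq C\Bigl(\sup_\Omega|u|+\sigma+\|f\|_{\infty}^{\frac1{p-1}}\Bigr),
\end{equation}
where $C$ depends only on $\Omega,X,\mu,K,p,\Lambda,\gamma,\alpha$.
\end{theorem}
\begin{proof}
By Remark~\ref{rmk:scaling} we may assume that $u$ is normalized. Suppose first that $X$ is free, and set $U'=B(a_0,t_0/2)$. Let $a\in U'$. By Proposition~\ref{prop:decay} and Lemma~\ref{lem:dyadic}, the slopes of the best affine approximations on $B(a,t)$ converge as $t\to0$ to a vector $\xi(a)$ with $|\xi(a)|\leq C$, and
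\begin{equation}\label{eq:Taylor}
 |u(x)-u(a)-\ip{\xi(a)}{\pi_a(x)}|\leq Cd(a,x)^{1+\alpha}\qquad\text{for $d(a,x)<t_0/2$}.
\end{equation}
For $x=\exp(sX_j)(a)$ we have $\pi_a(x)=se_j$ and $d(a,x)\leq|s|$. Thus the difference quotients of $u$ along the flow of $X_j$ converge uniformly to $\xi_j$, and so $Xu=\xi$ on $U'$. Let $a,b\in U'$ be such that $t=d(a,b)\in(0,t_0/4)$. Comparing the expansions~\eqref{eq:Taylor} at $a$ and $b$ and using~\eqref{eq:pi2}, we find a constant $c$ such that
\begin{equation*}
 |c+\ip{\xi(a)-\xi(b)}{\pi_b}|\leq Ct^{1+\alpha}\qquad\text{on $B(b,t)$}.
\end{equation*}
By~\eqref{eq:pi3} this gives $|\xi(a)-\xi(b)|\leq Ct^\alpha$. Hence $\sup_{U'}|Xu|+[Xu]_{\alpha,U'}\leq C$.

Now let $X$ be arbitrary and $x_0\in\Omega$. Let $\tilde X$ be the free system given by Proposition~\ref{prop:RS}, and set $a_0=(x_0,0)$. The projection $(x,y)\mapsto x$ does not increase distances, and so $A$ remains admissible for $\tilde X$. By Lemma~\ref{lem:lift}, $\tilde u$ is a normalized solution and $\tilde X\tilde u=Xu$. The first part of the proof thus applies to $\tilde u$. If $x$ and $x'$ are close enough to $x_0$, then a horizontal curve of length at most $2d(x,x')$ from $x$ to $x'$ lifts to a horizontal curve of the same length in $U'$ starting at $(x,0)$. It follows that $|Xu(x)|\leq C$ and $|Xu(x)-Xu(x')|\leq Cd(x,x')^\alpha$ on a neighborhood of $x_0$ that does not depend on $u$. Covering $K$ by finitely many such neighborhoods proves~\eqref{eq:main}.
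\end{proof}

\begin{remark}
The theorem is local. It therefore applies to unbounded solutions on relatively compact subsets, and to the $p$-Laplacian of any sub-Riemannian manifold with a smooth volume. If the distribution has constant rank, then by using a local orthonormal frame we may take $m$ equal to that rank.
\end{remark}

\section{The Sharp Exponent}\label{sec:sharp}
In this section, we specialize to the $p$-Laplacian and determine the range of exponents.

\subsection{Comparison with Euclidean space}
\begin{definition}
We let $\alpha(m,p)$ be the supremum of the numbers $\alpha\in(0,1)$ for which there is $C$ such that $[\nabla h]_{\alpha,B_{1/2}}\leq C\sup_{B_1}|h|$ for all bounded $p$-harmonic functions $h$ on the unit ball of $\R^m$.
\end{definition}

By Proposition~\ref{prop:Euclid} we have $\alpha(m,p)\in(0,1]$.

\begin{theorem}\label{thm:sharp}
Let $p\in(1,\infty)$ and $\alpha\in(0,1)$.
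\begin{enumerate}
\item If $\alpha<\alpha(m,p)$, then the estimate~\eqref{eq:intro-estimate} holds for the bounded $p$-harmonic functions of every H\"ormander system of $m$ vector fields. If moreover $\alpha\leq1/(p-1)$, then it holds for all bounded solutions of~\eqref{eq:intro} with $f\in L^\infty$.
\item If $\alpha>\alpha(m,p)$, then on every Carnot group of rank $m$ the estimate~\eqref{eq:intro-estimate} fails for $p$-harmonic functions, for suitable $\Omega$ and $K$.
\end{enumerate}
\end{theorem}
\begin{proof}
Suppose that $\alpha<\alpha(m,p)$. Then the Euclidean estimate holds for some $\alpha'>\alpha$. If $h$ is $p$-harmonic on $\R^m$ and $|h(y)|\leq C(1+|y|)^{1+\alpha}$, then scaling gives $[\nabla h]_{\alpha',B_{R/2}}\leq CR^{\alpha-\alpha'}$ for $R\geq1$. Thus $h$ is affine. Hence $\alpha$ is a Liouville exponent of $A_p$, and (1) follows from Theorem~\ref{thm:main}.

Let $G$ be a Carnot group of rank $m$, and set $\Omega=\pi^{-1}(B_1)$. If $h$ is $p$-harmonic on $B_1$, then by Lemma~\ref{lem:lift} the function $u=h\circ\pi$ is $p$-harmonic on $\Omega$, and $Yu=\nabla h\circ\pi$. For $y,y'\in B_{1/2}$, the points $x=(y,0)$ and $x'=x\cdot(y'-y,0)$ lie in a fixed compact set $K\subset\Omega$. They project to $y$ and $y'$, and they are joined in $\Omega$ by a horizontal segment of length $|y-y'|$. Therefore, \eqref{eq:intro-estimate} for $(\Omega,K)$ implies the Euclidean estimate with the same exponent. This proves (2).
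\end{proof}

\subsection{Example: systems of two vector fields}
Set
\begin{equation*}
 \alpha_p=\frac{p+\sqrt{p^2+12p-12}}{6(p-1)}.
\end{equation*}
We have $\alpha_p\geq1$ for $p\leq2$, and $1/(p-1)<\alpha_p<1$ for $p>2$. Iwaniec-Manfredi~\cite{IM} proved that, for $p>2$, planar $p$-harmonic functions are $C^{1,\alpha_p}$ and that this exponent cannot be increased. We need the corresponding statement at infinity. We derive it by their hodograph method.

\begin{lemma}\label{lem:plane}
Every $\alpha\in(0,1)$ with $\alpha<\alpha_p$ is a Liouville exponent of $A_p$ on $\R^2$.
\end{lemma}
\begin{proof}
Let $h$ be a non-affine $p$-harmonic function on $\R^2=\C$ such that $|h(x)|\leq C(1+|x|)^{1+\alpha}$. By Proposition~\ref{prop:Euclid} we have $|\nabla h(x)|\leq C(1+|x|)^\alpha$. The map $\partial_1h-i\partial_2h$ is quasiregular~\cite{Man}. Hence it is of the form $P\circ\chi$, where $P$ is entire and $\chi$ is a quasiconformal homeomorphism of $\C$. Both $\chi$ and $\chi^{-1}$ have polynomial growth, lie in $W^{1,2}_\loc$, preserve null sets, and have non-zero Jacobian almost everywhere (see~\cite[Chapters~3 and~5]{AIM}). In particular, $P$ is a polynomial, of degree $k\geq1$ say.

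For large $\rho_0$, the map $\xi=\nabla h(x)$ is thus an orientation-reversing $k$-sheeted covering of $\{|\xi|>\rho_0\}$ by a connected neighborhood of infinity. Writing $\xi=\rho e^{i\vartheta}$, its inverse is a function $x(\rho,\vartheta)$ which is $2\pi k$-periodic in $\vartheta$ and grows polynomially in $\rho$. For large $\rho$, the loop $x(\rho,\vartheta)$, $0\leq\vartheta\leq2\pi k$, has winding number $-1$ about the origin.

The Legendre transform $H=\ip x\xi-h(x)$ satisfies $\nabla_\xi H=x$. Thus $H\in W^{2,2}_\loc$, and its Hessian is almost everywhere the inverse of that of $h$. In the region considered $h$ is smooth and $\Delta h+(p-2)|\nabla h|^{-2}\ip{D^2h\,\nabla h}{\nabla h}=0$. This turns into
\begin{equation*}
 H_{\rho\rho}+(p-1)\left(\rho^{-1}H_\rho+\rho^{-2}H_{\vartheta\vartheta}\right)=0.
\end{equation*}
In the variables $(\log\rho,\vartheta)$ this is an elliptic equation with constant coefficients, and so $H$ is smooth. For $\lambda\in k^{-1}\Z\setminus0$, the Fourier coefficient of $e^{i\lambda\vartheta}$ in $H$ is a combination of $\rho^{s_+(\lambda)}$ and $\rho^{s_-(\lambda)}$, where $s_-(\lambda)<0<s_+(\lambda)$ are the roots of
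\begin{equation*}
 s^2+(p-2)s=(p-1)\lambda^2.
\end{equation*}
The root $s_+$ increases strictly to $\infty$ with $|\lambda|$, and we have $s_+(1)=1$ and $s_+(2)=1+1/\alpha_p$. Since $H$ grows polynomially, only finitely many terms $\rho^{s_+(\lambda)}$ occur. The sum of the terms $\rho^{s_-(\lambda)}$ is a solution whose $L^2$-norm in $\vartheta$ stays bounded as $\rho\to\infty$. By interior estimates its gradient is $O(\rho^{-1})$. The mode $\lambda=0$ has gradient $O(\rho^{1-p})$.

As $|x|\to\infty$ when $\rho\to\infty$, the function $H$ must have a leading term $c\rho^s\cos(\lambda\vartheta+\vartheta_0)$, with $c\neq0$, $\lambda>1$ and $s=s_+(\lambda)$. Thus,
\begin{equation*}
 x=c\rho^{s-1}e^{i\vartheta}\bigl(s\cos(\lambda\vartheta+\vartheta_0)-i\lambda\sin(\lambda\vartheta+\vartheta_0)+o(1)\bigr).
\end{equation*}
This loop has winding number $k-k\lambda$, and so $\lambda=1+1/k\leq2$. It follows that $|x|\leq C\rho^{1/\alpha_p}$, i.e., $|\nabla h(x)|\geq C^{-1}|x|^{\alpha_p}$ near infinity. This is impossible when $\alpha<\alpha_p$.
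\end{proof}

Lemma~\ref{lem:plane} and case (II) of Theorem~\ref{thm:main} give the following result.

\begin{corollary}\label{cor:rank2}
Let $X=(X_1,X_2)$ be any H\"ormander system of two vector fields, and let $u$ be a bounded solution of~\eqref{eq:intro} with $f\in L^\infty$. Then~\eqref{eq:intro-estimate} holds in each of the following cases:
\begin{enumerate}
\item[(i)] $1<p\leq2$ and $\alpha<1$.
\item[(ii)] $p>2$ and $\alpha=1/(p-1)$.
\item[(iii)] $p>2$, $f=0$ and $\alpha<\alpha_p$.
\end{enumerate}
\end{corollary}

\begin{remark}
On a Carnot group of rank~2 the exponents in (ii) and (iii) cannot be increased. For (ii) this is shown by the function $|x_1|^{p/(p-1)}$, whose $p$-Laplacian is constant. For (iii) we pull back by $\pi$ the planar examples of~\cite{IM}, which are not $C^{1,\alpha}$ for any $\alpha>\alpha_p$. In particular, taking $G=\R^2$ gives $\alpha(2,p)=\min\{1,\alpha_p\}$.
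\end{remark}

\end{document}
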